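\documentclass[11pt,oneside]{amsart}
\usepackage{geometry,amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Flt}{\mathrm{Flt}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\one}{\mathbf{1}}

\title{Short Lattice Bases and Flatness for Unimodular Simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Khinchine's flatness theorem says that a convex body of large lattice width contains a lattice point. This paper determines, up to a constant factor, how much wider the body must be to contain an affine basis of the lattice.

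We show that if the lattice translates of a convex body $K$ cover $\R^n$, then every translate of $CK$ contains an affine basis, where $C$ is an absolute constant. Hence the generalized flatness constant of the unimodular simplex, introduced by Averkov, Hofscheier and Nill, has the same order as the ordinary flatness constant. In particular it is $n^{1+o(1)}$; the earlier bound was $n^{2+o(1)}$.

It also follows that every lattice, in every norm, has a basis no longer than a constant times its covering radius. For Euclidean lattices, we deduce versions for bases of Banaszczyk's transference theorem and Minkowski's second theorem, both of optimal order.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Flatness and transference}
Let $\Lambda\subset\R^n$ be a lattice of rank $n$, with dual $\Lambda^*$, and let $K$ be a convex body. The \textbf{lattice width} and the \textbf{covering radius} of $K$ are
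\[
w(K)=\min_{0\ne y\in\Lambda^*}\ \max_{x,x'\in K}y(x-x'),\qquad
\mu(K,\Lambda)=\min\{s: sK+\Lambda=\R^n\}.
\]
The \textbf{flatness constant} $\Flt_n$ is the supremum of $w(K)$ over bodies containing no lattice point. Khinchine proved that it is finite, and Kannan and Lov\'asz \cite{KL} that it is $O(n^2)$. Dilates of the standard simplex show that $\Flt_n\ge n$, and Reis and Rothvoss \cite{RR} proved
\begin{equation}\label{eqn:RR}
\Flt_n=O(n\log^3 n).
\end{equation}
For the Euclidean ball, the corresponding result is Banaszczyk's transference theorem \cite{Ban}. Writing $\lambda_i$ for the successive minima, it states that
\begin{equation}\label{eqn:ban}
\mu(\Lambda)\,\lambda_1(\Lambda^*)\le n/2,\qquad \lambda_n(\Lambda)\,\lambda_1(\Lambda^*)\le n.
\end{equation}

\subsection{Flatness and transference for bases}
These theorems produce lattice points, or linearly independent lattice vectors. We are interested in producing a basis. Points $p_0,\dots,p_n\in\Lambda$ form an \textbf{affine basis} if the differences $p_i-p_0$ are a basis of $\Lambda$. Their convex hull is a \textbf{unimodular simplex}.

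\begin{definition}[Averkov--Hofscheier--Nill \cite{AHN}]
The \textbf{generalized flatness constant} $\Flt_n(\Delta_n)$ is the supremum of $w(K)$ over convex bodies containing no unimodular simplex.
\end{definition}

The problem of estimating this constant arose in \cite{AHN} from questions on spanning lattice polytopes and on the Gromov width of toric manifolds. The upper bound proved there has order $n\cdot\Flt_n$, which leaves the order of growth between $n$ and $n^{2+o(1)}$. The value for $n=2$ was found by Codenotti, Hall and Hofscheier \cite{CHH}.

A loss of this kind is familiar. The classical procedure of Mahler and Weyl converts $n$ independent lattice vectors into a basis, but lengthens them by a factor of up to $n/2$, or $\sqrt n/2$ in the Euclidean norm. The lattice $\Z^n+\Z(\frac12,\dots,\frac12)$ shows that these factors are needed. With \eqref{eqn:ban}, one gets a Euclidean basis of length $O(n^{3/2})/\lambda_1(\Lambda^*)$. Cai \cite{Cai} gave the bound $O(n)/\lambda_1(\Lambda^*)$ for generating sets, but a generating set need not contain a basis. To our knowledge, no better orders of growth were known for either problem.

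\subsection{Results of this paper}
We show that only a constant is lost if lengths are compared with the covering radius.

\subsubsection{Bases in covering bodies}
Say that $K$ is a \textbf{covering body} for $\Lambda$ if $K+\Lambda=\R^n$, or equivalently if every translate of $K$ contains a lattice point. No symmetry is assumed.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, if $K$ is a covering body for a lattice $\Lambda\subset\R^n$, then every translate of $CK$ contains an affine basis of $\Lambda$.
\end{theorem}

\subsubsection{Consequences}
The first consequence identifies the two flatness problems up to a constant.

\begin{corollary}[Flatness for unimodular simplices]\label{cor:flat}
For all $n$,
\[
\Flt_n\le\Flt_n(\Delta_n)\le C\cdot\Flt_n.
\]
In particular, $n\le \Flt_n(\Delta_n)=O(n\log^3n)$.
\end{corollary}

We do not improve the bound on $\Flt_n$ itself, but any sharpening of \eqref{eqn:RR} carries over. In the Euclidean case we obtain the exact orders of growth.

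\begin{corollary}[Short bases]\label{cor:bases}
There is an absolute constant $C'$ such that every lattice $\Lambda\subset\R^n$ has:
\begin{enumerate}
\item[(i)] for each norm, with unit ball $B$, a basis with $\max_i\|b_i\|\le C'\mu(B,\Lambda)$;
\item[(ii)] a basis with $\max_i\|b_i\|_2\le C'n/\lambda_1(\Lambda^*)$;
\item[(iii)] a basis with $\prod_i\|b_i\|_2\le(C'\sqrt n)^n\det\Lambda$.
\end{enumerate}
Each bound is optimal apart from the value of $C'$.
\end{corollary}

For comparison, Korkin--Zolotarev reduction gives $(O(n))^n\det\Lambda$ in (iii); see \cite{LLS}.

\subsubsection{Generators and weights}\label{subsubsec:idea}
The proof starts from $n+k$ short generators, with $k$ much smaller than $n$, viewed as a surjection $\varphi:\Z^{n+k}\to\Lambda$. We look for integer \textbf{weights} $W:\Z^{n+k}\to\Z^k$ such that
\[
(\varphi,W):\Z^{n+k}\longrightarrow\Lambda\oplus\Z^k
\]
is an isomorphism. Then $\varphi$ carries any basis of $\ker W$ to a basis of $\Lambda$. We reserve a few generators and give them weights that form a table of digits. Every other weight can then be cancelled by boundedly many entries of the table.

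\begin{example}
Let $k=1$ and $W=(1,-1,-2,2,-4,4,5)$. The first six weights are a table in base $2$, and $\ker W$ has the basis
\[
\one_2+\one_1,\quad \one_3+2\cdot\one_1,\quad \one_4+\one_3,\quad \one_5+2\cdot\one_4,\quad \one_6+\one_5,\quad \one_7+\one_5+\one_2,
\]
where $\one_e$ denotes a unit vector. All coefficients are nonnegative, which is why $K$ need not be symmetric.
\end{example}

We will use a base of size about $n^{1/5}$, so that weights of polynomial size have boundedly many digits. We must also arrange that each generator has at most two nonzero weights.

Digit tables of this sort are used to construct short bases in lattice cryptography \cite{MP}. Our way of controlling the relevant primes follows Ekedahl's sieve \cite{Eke} and work on random integral matrices \cite{NW}. The generators themselves come from an estimate on carries, a subject studied in one dimension by Diaconis, Shao and Soundararajan \cite{DSS}. Its proof uses Bukh's method for sums of dilates \cite{Bukh}.

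\subsection{Structure of the paper}
Section \ref{sec:background} collects facts on lattices and convex bodies. In Section \ref{sec:reduction} we remove very short vectors. The generators are constructed in Section \ref{sec:generators} and the weights in Section \ref{sec:weights}, where we finish the proof of Theorem \ref{thm:main}. Section \ref{sec:applications} deduces the corollaries, and the appendix proves the estimate on carries.

\section{Background}\label{sec:background}

\subsection{Primitive systems}
A sublattice $V\subseteq\Lambda$ is \textbf{primitive} if $\Lambda/V$ is torsion-free. A \textbf{primitive system} is a basis of such a sublattice. Any integer values on a primitive system are attained by some element of $\Lambda^*$.

The \textbf{index} of linearly independent vectors $v_1,\dots,v_i\in\Lambda$ is the index of $\sum\Z v_j$ in $\Lambda\cap\sum\R v_j$. It divides the index of any larger independent system. The vectors are dependent in $\Lambda/\ell\Lambda$ exactly when the prime $\ell$ divides their index. The letter $\ell$ always denotes a prime.

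\subsection{Convex bodies}
We use two standard facts.
\begin{enumerate}
\item[(a)] (Minkowski--Radon) The body $K-K$ lies in a translate of $(n+1)K$.
\item[(b)] (Transference) Let $L$ be a lattice of full rank $r$ in a normed space, whose nonzero vectors have norm at least $\lambda$. Then $L^*$ contains $r$ independent vectors of dual norm at most $r^2/\lambda$.
\end{enumerate}
Fact (b) follows from \eqref{eqn:ban} and John's theorem.

\begin{lemma}\label{lem:count}
Let $K$ be a covering body for $\Lambda$. Then $\Lambda\cap(K-K)$ generates $\Lambda$. Moreover, for $s\ge1$ and $x\in\R^n$,
\[
(s-1)^n\frac{\vol K}{\det\Lambda}\ \le\ |\Lambda\cap(sK+x)|\ \le\ (s+1)^n\frac{\vol K}{\det\Lambda}.
\]
\end{lemma}

\begin{proof}
Let $H$ be the subgroup generated by $\Lambda\cap(K-K)$. The closed sets $K+H$ and $K+(\Lambda\setminus H)$ are disjoint and cover $\R^n$, so the second is empty.

Choose a measurable fundamental domain $F\subseteq K$, and let $v$ range over $\Lambda\cap(sK+x)$. The sets $v+F$ are disjoint and lie in $(s+1)K+x$. The sets $v-F$ cover $(s-1)K+x$, since for any $z$ in that body, $z+F$ contains a lattice point and lies in $sK+x$.
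\end{proof}

\section{Removing very short vectors}\label{sec:reduction}

From now until Section \ref{sec:applications}, $\|\cdot\|$ is the norm with unit ball $K-K$, and $\|\cdot\|_*$ is its dual. Most of our work concerns the following situation.

\begin{condition}\label{cond:main}
The body $K$ is a covering body for $\Lambda\subset\R^n$, it contains $0$, and $\|v\|>n^{-2}$ for all nonzero $v\in\Lambda$.
\end{condition}

\begin{theorem}\label{thm:core}
There is an absolute constant $n_0$ such that, under Condition \ref{cond:main} with $n\ge n_0$, the body $2735K$ contains a basis of $\Lambda$.
\end{theorem}

The proof occupies Sections \ref{sec:generators} and \ref{sec:weights}. The remaining cases are handled by projection.

\begin{lemma}\label{lem:project}
Let $v\in\Lambda$ be primitive, and let $\pi:\R^n\to\R^n/\R v$ be the projection. If a translate of $c\,\pi(K)$ contains an affine basis of $\pi(\Lambda)$, then a translate of $(c+2\|v\|)K$ contains an affine basis of $\Lambda$.
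\end{lemma}

\begin{proof}
Lift the given affine basis to points $x_0,\dots,x_{n-1}$ of a translate of $cK$. Each segment $[x_i,x_i+v]$ contains a lattice point $p_i$, and $p_0,\dots,p_{n-1},p_0+v$ is an affine basis of $\Lambda$. It lies in a translate of $cK+[0,2v]$, and $[0,2v]$ lies in a translate of $2\|v\|K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:core}]
Put $c_n=2n$ for $n<n_0$, and
\[
c_n=\max\{2735,\ c_{n-1}+2n^{-2}\}\qquad\text{for } n\ge n_0.
\]
This sequence is bounded. We claim that \emph{some} translate of $c_nK$ contains an affine basis. This is trivial for $n=0$. For $n\ge1$, let $v$ be a shortest nonzero lattice vector, so $\|v\|\le1$ by Lemma \ref{lem:count}. Since $\pi(K)$ is a covering body for $\pi(\Lambda)$, the claim follows from Lemma \ref{lem:project} and induction if $n<n_0$ or $\|v\|\le n^{-2}$. Otherwise, translate $K$ to contain $0$, apply Theorem \ref{thm:core}, and adjoin $0$ to the resulting basis.

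Now suppose $c_nK+x$ contains an affine basis $P$. For any $x'$ there is a lattice point $u\in K+x'-x$, and then $P+u\subseteq(c_n+1)K+x'$. So we may take $C=1+\sup_n c_n$.
\end{proof}

In the rest of this section and the next two, we assume Condition \ref{cond:main} and take $n$ larger than a suitable absolute constant. All implied constants are absolute. As $0\in K$, points of $sK$ have norm at most $s$.

\begin{lemma}\label{lem:primes}
The index of any independent system in $\Lambda\cap75K$ has at most $n^2$ prime divisors.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:count}, we can extend the system to $n$ independent lattice vectors of norm at most $75$. Let $D$ be their index. The cross-polytope they span has volume $2^nD\det\Lambda/n!$ and lies in $75(K-K)$. Minkowski's first theorem gives $\vol(K-K)\le(2n^2)^n\det\Lambda$. Hence $D\le n!\,(75n^2)^n\le2^{n^2}$.
\end{proof}

\section{Short generators}\label{sec:generators}

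We fix the parameters
\[
N=\lfloor n^{1/5}\rfloor,\qquad k=4N^2,\qquad E=\{1,\dots,n+k\}.
\]
This section constructs a generating set with the following properties.

\begin{proposition}\label{prop:generators}
Let $T=\{1,\dots,t\}$ with $t\le n^{2/3}$. There are generators $(g_e)_{e\in E}$ of $\Lambda$ and disjoint sets $I_1,\dots,I_{k-1}\subseteq E\setminus T$ such that:
\begin{enumerate}
\item[(i)] $g_e\in10K$ for $e\in T$, and $g_e\in75K$ for all $e$;
\item[(ii)] for each $e\in T$ there is $y_e\in\Lambda^*$ with $\|y_e\|_*\le2n^{10}$ and $y_e(g_f)=\delta_{ef}$ for all $f\in T$;
\item[(iii)] for each $j$, the vectors $(g_e)_{e\notin I_j}$ form a primitive system.
\end{enumerate}
\end{proposition}

The generators indexed by $T$ will carry the tables, and we choose them first.

\subsection{The reserved generators}

\begin{lemma}\label{lem:reserved}
There are $g_1,\dots,g_t\in\Lambda\cap10K$ that form a primitive system and satisfy (ii).
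\end{lemma}

\begin{proof}
Choose the $g_i$ independently and uniformly from $\Lambda\cap10K$, and put $\delta=n^{-3}$. For $\theta\in\R^t$, write $g(\theta)=\sum\theta_ig_i$, and let $|\theta|$ be the distance from $\theta$ to $\Z^t$ in the maximum norm. We claim that, for some outcome,
\begin{equation}\label{eqn:separated}
\dist(g(\theta),\Lambda)\ge\delta|\theta|\qquad\text{for all }\theta\in\R^t.
\end{equation}

First fix $\theta\in[-\frac12,\frac12]^t$ having a coordinate with $|\theta_i|\ge\frac15$. We bound the probability that $\dist(g(\theta),\Lambda)\le2\delta$. Replacing $\theta$ by $-\theta$, we may assume $\theta_i>0$. Condition on the vectors other than $g_i$. To each value of $g_i$ for which the event occurs, assign a lattice point within $2\delta$ of $g(\theta)$. This assignment is injective, as two values with the same image are within $20\delta<n^{-2}$ of each other. Its image lies in a translate of $5K+2\delta(K-K)$, hence in a translate of $6K$ by fact (a). By Lemma \ref{lem:count}, the probability is at most $(7/9)^n$.

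The grid $n^{-5}\Z^t\cap[-\frac12,\frac12]^t$ has $e^{o(n)}$ points, so some outcome avoids all of these events on the grid. Rounding $\theta$ to the grid moves $g(\theta)$ by at most $10tn^{-5}\le\delta$. For this outcome, therefore, $\dist(g(\theta),\Lambda)\ge\delta$ whenever $|\theta|\ge\frac14$. For any $\theta\notin\Z^t$, the integer $m=\lfloor 1/(2|\theta|)\rfloor$ satisfies $|m\theta|\ge\frac14$. Thus $\dist(g(\theta),\Lambda)\ge\delta/m$, which proves \eqref{eqn:separated}.

By \eqref{eqn:separated}, $g(\theta)\in\Lambda$ only if $\theta\in\Z^t$. So the $g_i$ are a basis of a primitive sublattice $V$. Applying \eqref{eqn:separated} to small $\theta$ and rescaling gives $\|g(\theta)\|\ge\delta\|\theta\|_\infty$ for all $\theta$. By Hahn--Banach, there are real functionals $\eta_i$ with $\eta_i(g_j)=\delta_{ij}$ and $\|\eta_i\|_*\le n^3$.

It remains to make these integral. Suppose $v\in\Lambda$ and $\|v-g(\theta)\|\le n^{-7}$. Then $|\theta|\le n^{-4}$, so $v$ is within $n^{-7}+10tn^{-4}<n^{-2}$ of a point of $V$, and hence $v\in V$. Thus nonzero vectors of $\Lambda/V$ have quotient norm at least $n^{-7}$. By fact (b), the annihilator of $V$ has a real basis consisting of vectors of $\Lambda^*$ of norm at most $n^9$. Take $y_i\in\Lambda^*$ agreeing with $\eta_i$ on $V$, expand $y_i-\eta_i$ in this basis, and subtract the integer parts from $y_i$. Then $\|y_i\|_*\le n^3+n^{10}$.
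\end{proof}

\subsection{Carries}
The other generators will be random, and we need them to avoid subgroups of $\Lambda$. Call $A\subseteq(\Z/\ell^2)^j$ a \textbf{transversal} if it maps bijectively onto $(\Z/\ell)^j$.

\begin{proposition}\label{prop:carries}
There is an absolute constant $\beta<1$ such that, for any transversals $A_1,A_2,A_3\subseteq(\Z/\ell^2)^j$, the equation $a_1+a_2+a_3=0$ has at most $\beta^j\ell^{2j}$ solutions with $a_i\in A_i$.
\end{proposition}

The point is that $\beta$ does not depend on $\ell$. The proof is in the appendix.

\begin{definition}
Let $\sigma:\R^n/\Lambda\to K$ be a measurable section of the quotient map. The \textbf{carry} is the random vector
\[
X=\sigma(x)+\sigma(y)+\sigma(-x-y)\ \in\ \Lambda\cap3K,
\]
where $x,y\in\R^n/\Lambda$ are independent and uniform. We write $Y\in\Lambda\cap 75K$ for the sum of $25$ independent copies of $X$.
\end{definition}

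\begin{lemma}\label{lem:avoid}
If $H\subseteq\Lambda$ and $\Lambda/H\cong(\Z/\ell)^j$, then $X$ lies in any given coset of $H$ with probability at most $\beta^j$. The same holds for $Y$.
\end{lemma}

\begin{proof}
Choose coordinates with $\Lambda=\Z^n$ and $H=\ell\Z^j\times\Z^{n-j}$, and let $a+H$ be the coset. The law of $X$ is unchanged if we replace $x,y$ by $x+u/\ell$ and $y+v/\ell$, with $u,v$ independent and uniform in $(\Z/\ell)^j\times\{0\}$. Condition on $x,y$, and lift them to $\R^n$. Let $f_1(u),f_2(v),f_3(w)\in(\Z/\ell^2)^j$ be given by the first $j$ coordinates of the integer vectors
\[
\ell\big(\sigma(x+\tfrac u\ell)-x\big),\qquad
\ell\big(\sigma(y+\tfrac v\ell)-y\big),\qquad
\ell\big(\sigma(-x-y+\tfrac w\ell)+x+y-a\big).
\]
Each $f_i$ reduces to the identity modulo $\ell$, so its image is a transversal. We have $X\in a+H$ exactly when $f_1(u)+f_2(v)+f_3(-u-v)=0$, so Proposition \ref{prop:carries} applies. For $Y$, condition on all but one of the summands.
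\end{proof}

We cannot sum this bound over all primes, since each value of $X$ might be divisible by a prime of its own. Passing from $X$ to $Y$ removes the difficulty.

\begin{lemma}\label{lem:primitive}
Let $V\subseteq\Lambda$ be primitive of corank at least $2N$, with a basis in $75K$. Then the image of $Y$ in $Q=\Lambda/V$ is primitive with probability $1-O(n^{-3})$.
\end{lemma}

\begin{proof}
Let $X_1,\dots,X_N$ be the images in $Q$ of independent copies of $X$. Let $\mathcal G$ be the event that they are linearly independent and have rank at least $N-1$ modulo every prime. If $\mathcal G$ fails, then there is an $i$ such that $X_1,\dots,X_{i-1}$ are independent and one of the following holds:
\begin{itemize}
\item $X_i$ lies in their real span;
\item for some $\ell$ dividing their index, $X_i$ lies in their span modulo $\ell$.
\end{itemize}
Condition on $X_1,\dots,X_{i-1}$. The lattice points of their real span lie in a subgroup with quotient $(\Z/2)^N$, so the first alternative has probability at most $\beta^N$. In the second, Lemma \ref{lem:primes} allows at most $n^2$ primes, and each contributes at most $\beta^N$. So $\mathcal G$ fails with probability at most $N(n^2+1)\beta^N$.

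Suppose $\mathcal G$ holds. If $S$ is nonempty and $\sum_{i\in S}X_i$ is divisible by $\ell$, then the indicator vector of $S$ is a relation modulo $\ell$. In particular $\ell$ divides the index of $X_1,\dots,X_N$, which leaves at most $n^2$ primes. For each of them the relations form a line, and a line contains at most one nonzero $0/1$ vector. So at most $n^2$ nonempty subsets have an imprimitive sum.

Every sum of $25$ distinct $X_i$ is distributed as the image of $Y$. Averaging over these sums, that image is imprimitive with probability at most
\[
n^2\binom N{25}^{-1}+N(n^2+1)\beta^N=O(n^{-3}).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:generators}}
Take $g_1,\dots,g_t$ from Lemma \ref{lem:reserved}, and let the other $g_e$ be independent copies of $Y$. Then (i) and (ii) hold. Since $k^2=O(n^{4/5})$, we can fix disjoint sets $I_1,\dots,I_{k-1}\subseteq E\setminus T$, each of size $k+2N$.

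Each set $E\setminus I_j$ contains $T$ and has $n-2N$ elements. Reveal its random vectors one at a time and apply Lemma \ref{lem:primitive}. This shows that (iii) fails with probability $O(k\cdot n\cdot n^{-3})=o(1)$.

To see that the $g_e$ generate, condition on a primitive outcome for $(g_e)_{e\notin I_1}$. Let $Q\cong\Z^{2N}$ be the quotient by these vectors. From $I_1$, form $4N$ disjoint batches of $N$ vectors. By Lemma \ref{lem:avoid}, a batch lies in a given proper subspace of $Q\otimes\R$, or of $Q/\ell Q$, with probability at most $\beta^N$. So, except with probability $2N\beta^N$, the first $2N$ batches generate a subgroup of finite index in $Q$. By Lemma \ref{lem:primes}, this index has at most $n^2$ prime divisors. For each such $\ell$, the last $2N$ batches span $Q/\ell Q$, except with probability $2N\beta^N$. Thus the $g_e$ generate $\Lambda$ with probability $1-o(1)$, and some outcome has all the required properties. \qed

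\section{From generators to a basis}\label{sec:weights}

\subsection{Tables}
\begin{definition}
The \textbf{table of depth $q$} is the list of the $2q(N-1)$ integers
\[
\pm dN^i\qquad(1\le d\le N-1,\quad 0\le i\le q-1),
\]
ordered by absolute value. It begins $1,-1$, and in each later pair the negative entry comes first.
\end{definition}

\begin{lemma}\label{lem:table}
Each entry after the first is the negative of a sum of at most two earlier entries. Each integer of absolute value less than $N^q$ is a sum of at most $q$ entries. Repetitions are allowed in these sums.
\end{lemma}

\begin{proof}
Each positive entry other than $1$ is a sum of two smaller positive entries, because $dN^i=(d-1)N^i+N^i$ and $N^i=(N-1)N^{i-1}+N^{i-1}$. This handles the negative entries other than $-1$. Every remaining entry after the first is the negative of its predecessor. The second assertion is expansion in base $N$.
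\end{proof}

We apply Proposition \ref{prop:generators} with
\[
T=T_1\sqcup\dots\sqcup T_{k-1}\sqcup T^*,\qquad |T_j|=32(N-1),\qquad |T^*|=500(N-1).
\]
This is allowed, since $t=O(n^{3/5})$. For $j<k$, let $u_j\in\Z^E$ be the table of depth $16$ on $T_j$, extended by zero. Half of $T^*$ will later carry the table of depth $125$.

Let $\varphi:\Z^E\to\Lambda$ send $\one_e$ to $g_e$. Its transpose $y\mapsto(y(g_e))_e$ identifies $\Lambda^*$ with a primitive sublattice of $\Z^E$ of corank $k$. Call a vector of $\Z^E$ \textbf{small} if its entries are at most $n^{11}$ in absolute value. We record what we know:
\begin{enumerate}
\item[(1)] The vectors $y_e$ are small, and $y_e$ agrees with $\one_e$ on $T$.
\item[(2)] The small vectors of $\Lambda^*$ span $\Lambda^*\otimes\R$, by fact (b).
\item[(3)] For each $j$, the unit vectors $(\one_e)_{e\in I_j}$ generate $\Z^E/\Lambda^*$.
\end{enumerate}
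Statement (3) holds because, by (iii), every integer vector agrees outside $I_j$ with an element of $\Lambda^*$.

\begin{proposition}\label{prop:weights}
There are $w_1,\dots,w_k\in\Z^E$, descending to a basis of $\Z^E/\Lambda^*$, and a subset $T_k\subset T^*$, such that:
\begin{itemize}
\item for $j<k$, the vector $w_j-u_j$ is supported on $I_j$ and has entries in $[0,n^3]$;
\item $w_k$ is zero on $T_1,\dots,T_{k-1}$, is the table of depth $125$ on $T_k$, and satisfies $\|w_k\|_\infty\le2(N^{125}-1)$.
\end{itemize}
\end{proposition}

We construct the first $k-1$ weights by a sieve, and the last by rounding.

\subsection{The first $k-1$ weights}
Let $j<k$, and suppose that $w_1,\dots,w_{j-1}$ descend to a primitive system in $\Z^E/\Lambda^*$. Then
\[
\Gamma=\Lambda^*+\Z w_1+\dots+\Z w_{j-1}
\]
is primitive of corank at least $2$, and its small vectors span $\Gamma\otimes\R$. We write a bar for images in $\Z^E/\Gamma$.

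If one or two small vectors have linearly independent images, then these images are dependent modulo at most $n^2$ primes. Indeed, adjoin to them a maximal independent set of small vectors of $\Gamma$. Each such prime divides every maximal minor of the resulting matrix. One of these minors is nonzero, and its absolute value is at most $(2n)!\,n^{22n}\le2^{n^2}$.

Put $M=n^3$ and
\[
w=u_j+\sum_{e\in I_j}c_e\one_e,
\]
with the $c_e$ independent and uniform in $\{1,\dots,M\}$. We show that $\bar w$ is primitive with positive probability.

\smallskip
\noindent\textbf{The primes $\ell\le M$.} By (3), two of the classes $\bar\one_e$ with $e\in I_j$ are independent modulo $\ell$. Given the other coefficients, the condition $\ell\mid\bar w$ determines these two modulo $\ell$. The total probability for these primes is at most
\[
\sum_{\ell\le M}\Big(\frac1\ell+\frac1M\Big)^2\le\sum_\ell\frac1{\ell^2}+o(1)<\frac12.
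\]

\noindent\textbf{The primes $\ell>M$.} Fix $e,f\in I_j$ with $\bar\one_e,\bar\one_f$ linearly independent. At most $n^2$ primes divide $\bar\one_e$. By the previous argument, those exceeding $M$ contribute at most $n^2/M^2$ in all.

For the others, put $w'=w-c_e\one_e$. The classes $\bar w'$ and $\bar\one_e$ are linearly dependent with probability at most $1/M$, as one sees by revealing $c_f$ last. Condition on a value of $w'$ for which they are independent. A prime dividing $\bar w$ makes them dependent, so there are at most $n^2$ candidates. If a candidate exceeds $M$ and does not divide $\bar\one_e$, then it divides $\bar w$ for at most one value of $c_e$. So the primes $\ell>M$ contribute at most $n^2/M^2+1/M+n^2/M=o(1)$.

\smallskip
Some outcome $w$ therefore has primitive image, and we take it as $w_j$.

\subsection{The last weight}
Now let $\Gamma=\Lambda^*+\sum_{j<k}\Z w_j$. This is the kernel of a surjection $R:\Z^E\to\Z$, and we need $R(w_k)=1$. The numbers $R_e=R(\one_e)$ may be very large, but only their relative sizes will matter.

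Let $T_k$ be the half of $T^*$ on which $|R_e|$ is smallest. Fix a bijection $e\mapsto e'$ from $T_k$ to the other half, so that $|R_e|\le|R_{e'}|$. Define $\xi\in\R^E$ to be the table of depth $125$ on $T_k$, with
\[
\xi_{e'}=-\xi_eR_e/R_{e'}\qquad(e\in T_k),
\]
and zero outside $T^*$. If $R_{e'}=0$, take $\xi_{e'}=0$. Then
\[
R(\xi)=0\qquad\text{and}\qquad\|\xi\|_\infty\le N^{125}-1.
\]

Choose $w^0\in\Z^E$ with $R(w^0)=1$, and $f\in E$ with $R_f\ne0$. The vector $w^0-\xi-\one_f/R_f$ lies in $\Gamma\otimes\R$. Expand it in independent small vectors of $\Gamma$, and subtract the integer parts from $w^0$. We obtain $w'\in\Z^E$ with
\[
R(w')=1,\qquad\|w'-\xi\|_\infty\le1+2n\cdot n^{11}\le3n^{12}.
\]
Since $\xi$ is integral on $T_1\cup\dots\cup T_k$, we may put
\[
w_k=w'+\sum_{e\in T_1\cup\dots\cup T_k}(\xi_e-w'_e)\,y_e.
\]
Then $R(w_k)=1$, and by (1), $w_k$ agrees with $\xi$ on $T_1\cup\dots\cup T_k$. Finally,
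\[
\|w_k-\xi\|_\infty\le3n^{12}(1+tn^{11})\le n^{24}\le N^{125}-1.
\]
This proves Proposition \ref{prop:weights}. \qed

\begin{remark}
It is important that $T_k$ is chosen after $R$. If it were fixed in advance, extending the table by means of the $y_e$ could produce weights polynomially larger than anything the table represents, whatever its depth.
\end{remark}

\subsection{Proof of Theorem \ref{thm:core}}
Let $W:\Z^E\to\Z^k$ be the matrix with rows $w_1,\dots,w_k$. The transpose of
\[
(\varphi,W):\Z^E\to\Lambda\oplus\Z^k
\]
is surjective by Proposition \ref{prop:weights}, and both sides have rank $n+k$. Hence $(\varphi,W)$ is an isomorphism, and so is $\varphi:\ker W\to\Lambda$.

For $e\in T_j$, the column $W(\one_e)$ is the corresponding table entry times the $j$-th unit vector. Let $r_j\in T_j$ be the position of the entry $1$. For each of the $n$ indices $e\notin\{r_1,\dots,r_k\}$, Lemma \ref{lem:table} provides a vector
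\[
v_e=\one_e+\one_{f_1}+\dots+\one_{f_s}\in\ker W,\qquad f_1,\dots,f_s\in T_1\cup\dots\cup T_k,
\]
as follows.
\begin{itemize}
\item If $e\in T_j$ for some $j\le k$, we use at most two earlier positions of $T_j$.
\item Otherwise, since the sets $I_j$ are disjoint, at most one of the first $k-1$ entries of $W(\one_e)$ is nonzero. It is at most $n^3<N^{16}$, so at most $16$ table entries cancel it. The last entry is cancelled by at most $250$ entries of the last table.
\end{itemize}

Order $E$ with the tables first, each in its own order. The $v_e$, together with the $\one_{r_j}$, then form a unitriangular basis of $\Z^E$. The $W(\one_{r_j})$ are a basis of $\Z^k$, so the $v_e$ are a basis of $\ker W$. Consequently the $\varphi(v_e)$ are a basis of $\Lambda$. As $s\le266$ and $0\in K$,
\[
\varphi(v_e)\in75K+266\cdot10K=2735K.
\]
This completes the proof of Theorem \ref{thm:core}, and hence of Theorem \ref{thm:main}. \qed

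\section{Flatness constants and short bases}\label{sec:applications}

\begin{proof}[Proof of Corollary \ref{cor:flat}]
A body with no lattice point contains no unimodular simplex, which gives the first inequality. If $w(K)>C\cdot\Flt_n$, then every translate of $K/C$ contains a lattice point. So $K/C$ is a covering body, and $K$ contains an affine basis by Theorem \ref{thm:main}. The last assertion follows from \eqref{eqn:RR}.
\end{proof}

\begin{remark}
Applying this to $K/m$ shows that width greater than $Cm\cdot\Flt_n$ forces $K$ to contain the $m$-th dilate of a unimodular simplex.
\end{remark}

For the product bound we need two facts about Euclidean lattices. A lattice is \textbf{stable} if it has determinant $1$ and no sublattice has smaller determinant. First, every lattice has a filtration $0=\Lambda_0\subset\dots\subset\Lambda_m=\Lambda$ by primitive sublattices, in which $\Lambda_i/\Lambda_{i-1}$ is a stable lattice scaled by $s_i$, with $s_1<\dots<s_m$; see \cite[\S2]{RSD}. Second, a stable lattice of rank $r$ has covering radius $O(\sqrt r)$. Regev and Stephens-Davidowitz \cite[\S6]{RSD} derived this from the slicing conjecture, which was proved by Klartag and Lehec \cite{KLe}.

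\begin{proof}[Proof of Corollary \ref{cor:bases}]
For (i), apply Theorem \ref{thm:main} to $\mu(B,\Lambda)B$ and take differences. Part (ii) follows from (i) and \eqref{eqn:ban}.

For (iii), use the filtration above, and let $r_i$ be the rank of $\Lambda_i/\Lambda_{i-1}$. By (i), this quotient has a basis of length $O(s_i\sqrt{r_i})$. Rounding one quotient at a time gives
\[
\mu(\Lambda_{i-1})^2\le\sum_{h<i}\mu(\Lambda_h/\Lambda_{h-1})^2=O(ns_i^2),
\]
so these basis vectors have lifts to $\Lambda_i$ of length $O(s_i\sqrt n)$. The lifts, over all $i$, form a basis of $\Lambda$. Since $\prod_is_i^{r_i}=\det\Lambda$, this proves (iii).

Finally, we check optimality. For (i), take $\Z^n$ with the maximum norm. For (ii) and (iii), the Conway--Thompson theorem \cite[Ch.~II]{MH} gives self-dual lattices with $\lambda_1\ge c\sqrt n$, for an absolute constant $c>0$.
\end{proof}

\appendix
\section{The proof of Proposition \ref{prop:carries}}

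For a finite subset $A$ of an abelian group, let $\mathrm E(A)$ be the number of solutions of $a_1+a_2=a_3+a_4$ in $A$. We write $mA$ for an iterated sumset and $m\cdot A$ for a dilate. We use three results from \cite[Chs.~2 and 6]{TV}.
\begin{itemize}
\item (Balog--Szemer\'edi--Gowers) There is an absolute $b\ge1$ such that, if $\mathrm E(A)\ge|A|^3/M$ and $L=(2M)^b$, then some $A'\subseteq A$ has $|A'|\ge|A|/L$ and $|A'+A'|\le L|A'|$.
\item (Pl\"unnecke--Ruzsa) If $|A+A|\le L|A|$, then $|rA-sA|\le L^{r+s}|A|$.
\item (Ruzsa's covering lemma) If $|S+A|\le Q|A|$, then $S\subseteq A-A+Z$ for some set $Z$ with $|Z|\le Q$.
\end{itemize}

\begin{lemma}\label{lem:energy}
A transversal $A\subseteq(\Z/\ell^2)^j$ satisfies $\mathrm E(A)\le2^{-j/(11b)}|A|^3$.
\end{lemma}

\begin{proof}
Write $\mathrm E(A)=|A|^3/M$, take $A'$ and $L$ as above, and put $D=A'-A'$. Since $|3D+A'|\le L^7|A'|$, we have $3D\subseteq D+Z$ with $|Z|\le L^7$.

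We claim that, for $m\ge1$, we have $m\cdot D\subseteq D+Z_m$ with $|Z_m|\le L^{7\lfloor\log_2m\rfloor}$. Take $Z_1=\{0\}$. If $m=2m'$ or $m=2m'+1$, then, as $0\in D$,
\[
m\cdot D\subseteq 2\cdot(D+Z_{m'})+D\subseteq3D+2\cdot Z_{m'}\subseteq D+Z+2\cdot Z_{m'}.
\]
The claim follows by induction.

The map $(a,a')\mapsto a+\ell a'$ is injective on $A'\times A'$, because the elements of $A'$ are distinct modulo $\ell$. Its image lies in a translate of $A'+\ell\cdot D$. Therefore
\[
|A'|^2\le|A'+D|\,|Z_\ell|\le L^{3+7\log_2\ell}|A'|.
\]
It follows that $\ell^j\le L|A'|\le L^{11\log_2\ell}$, that is, $2^j\le(2M)^{11b}$.

Now apply this to the transversal $A^m\subseteq(\Z/\ell^2)^{jm}$, whose energy is $\mathrm E(A)^m$. We get $2^{jm}\le(2M^m)^{11b}$. Letting $m\to\infty$ gives $M\ge2^{j/(11b)}$.
\end{proof}

Two applications of the Cauchy--Schwarz inequality bound the number of solutions in Proposition \ref{prop:carries} by
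\[
|A_3|^{1/2}\,\mathrm E(A_1)^{1/4}\,\mathrm E(A_2)^{1/4}\le2^{-j/(22b)}\ell^{2j}.
\]
So we may take $\beta=2^{-1/(22b)}$. \qed

\end{document}
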